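\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{corm}[thmm]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}

\begin{document}
\title[Lifting conjugacies of plane foliation germs]{Lifting of conjugacies and topological classification of germs of plane holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a topological conjugacy between two germs of singular holomorphic foliations of $(\C^2,0)$ can always be replaced by one that extends to a homeomorphism between their reductions of singularities. No hypothesis is made on the foliations: saddle-nodes, divergent separatrices, dicritical components and non-linearizable saddles are allowed. We deduce a complete system of topological invariants, made of data in one complex variable.
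\end{abstract}

\maketitle
\tableofcontents

\section*{Vocabulary}

- Unless otherwise stated, a \emph{path} lies in a leaf, and a \emph{homotopy of paths} lies in a leaf and fixes the endpoints. A continuous map is \emph{foliated} if it sends leaves into leaves.

- A reduced singular point with ratio of eigenvalues $\lambda\in\C\setminus\Q_{>0}$ is a \emph{saddle-node} if $\lambda=0$, a \emph{node} if $\lambda>0$, and a \emph{saddle} in all other cases, including $\lambda\notin\R$. A saddle-node is \emph{convergent} or \emph{divergent} according to the nature of its weak separatrix. Elsewhere, separatrices are convergent curves. A separatrix is \emph{isolated} if its strict transform meets no dicritical component.

- Objects attached to a second foliation $\F'$ carry a prime.

\section{Introduction}

Let $\F$ and $\F'$ be germs of holomorphic foliations with an isolated singular point at $0\in\C^2$. A \emph{topological conjugacy} between them is a germ of homeomorphism of $(\C^2,0)$ that sends leaves to leaves. As in \cite{MM3}, it is required to preserve the orientations of $\C^2$ and of the leaves. We say that it \emph{lifts} if it extends, after the minimal reductions of singularities, to a homeomorphism between neighbourhoods of the exceptional divisors.

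A homeomorphism sending a germ of curve $S$ to a germ $S'$ defines a \emph{marking}, namely the homotopy class of the induced map between the complements. Mar\'in and Mattei \cite{MM1} showed that each marking contains a homeomorphism that lifts to the desingularizations. This was a first step towards the same statement for foliations, on which their programme of topological classification rests. That statement is known for generalized curves (no saddle-node after reduction) under generic hypotheses, which force the conjugacy to be transversely holomorphic \cite{MM3,MM4,MMS1}. For arbitrary generalized curves, Rosas \cite{R2,R3} obtained extensions near some of the singular points. We refer to \cite{MMS2} for a survey.

The purpose of this work is to prove the statement in general.

\begin{thmm}\label{A}
Let $h$ be a topological conjugacy between $\F$ and $\F'$, and let $S$ be a finite union of separatrices of $\F$. There is a topological conjugacy between $\F$ and $\F'$ which lifts, sends $S$ to $h(S)$, and defines the same marking as $h$.
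\end{thmm}

In contrast with the case of curves, the lift cannot be asked to be holomorphic near the singular points, since non-real ratios of eigenvalues need not be topological invariants.

The earlier proofs start from the topology of the complement of the separatrices. In the presence of saddle-nodes this may carry almost no information. For example, the foliation $dx/x+d(y^n/x^b)=0$ has multiplicity $\min(n,b)$, and a residue computation shows that its only separatrix, even formal, is a line. Moreover, Teyssier \cite{Te} showed that the incompressibility of the leaves \cite{MM2} may fail. We therefore work inside the leaves. Our main tool is a foliated form of a fact used in the theory of Waldhausen, Jaco--Shalen and Johannson: an essential annulus in a graph manifold is vertical in one Seifert piece. Saddle-nodes complicate it, because an essential path may become inessential when it is pushed to a nearby leaf. We show that this causes no further cancellation, and we use the phenomenon to recognize saddle-nodes topologically.

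The proof also gives the classification. We define in \ref{matching} a \emph{matching} between two foliations. It consists of an isomorphism of their reduction trees, of homeomorphisms of $(\C,0)$ conjugating the holonomy representations, and of homeomorphisms of $\C$ conjugating the Martinet--Ramis invariants of the saddle-nodes. These maps must be compatible along the chains of the divisor.

\begin{thmm}\label{B}
Two non-reduced germs of foliations are topologically conjugate if and only if there is a matching between them.
\end{thmm}

A single saddle-node was classified topologically by Elizarov \cite{El}. Theorem~\ref{A} also shows that the topological type is compatible with blowing up.

\begin{corm}\label{Cor}
Topologically conjugate germs remain topologically conjugate, along the whole exceptional divisor, at every stage of their reductions. In particular the topological type of $\F$ determines the topological type of each singular point met during the reduction, and that of the holonomy representation of each invariant component.
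\end{corm}

This contains the conjecture of Cerveau and Sad on projective holonomy \cite{CS}. It also contains the invariance of the reduction tree and of the multiplicity, proved for generalized curves in \cite{CLS} and studied further in \cite{R1,MoR,CRS}.

\medskip
The paper is organized as follows.

- In Chapter~\ref{ch2} we decompose a neighbourhood of the divisor, describe the saddle-nodes, and give the precise form of the main theorem.

- In Chapter~\ref{ch3} we study families of paths in the leaves of one foliation.

- In Chapter~\ref{ch4} we prove Theorem~\ref{A}. We identify the image of each part of the decomposition, starting from the separatrices. We then conjugate the trees and construct the lift.

- In Chapter~\ref{ch5} we deduce Theorem~\ref{B} and Corollary~\ref{Cor}.

\section{Conjugacy of germs of foliations}\label{ch2}

\subsection{Reduction and decomposition of the divisor}
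In Chapters \ref{ch2} and \ref{ch3} the germ $\F$ is not reduced. Let $E:M\to\C^2$ be its minimal reduction. Thus the singular points are reduced, and the dicritical components are pairwise disjoint and everywhere transverse to the foliation. Let $S$ be a non-empty finite union of separatrices containing the isolated ones, represented by closed topological discs. Put
\[
\D=E^{-1}(S),\qquad A^*=A\setminus\D\quad\hbox{for }A\subset M .
\]
We regard such sets $A^*$ as germs along $\D$. Germs of maps between them are assumed to tend to $\D'$ when their argument tends to $\D$.

The \emph{special points} of an invariant component $D$ of $\D$ are its singular points and its intersections with dicritical components. Their number is the \emph{valence} of $D$. We choose the following charts.
\begin{itemize}
\item At a saddle, a unit bidisc in which the foliation is generated by $xA\partial_x+yB\partial_y$, with $\re A>0>\re B$.
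\item At a node, a unit bidisc with generator $x\partial_x+\lambda y\partial_y$.
\item At a saddle-node, the chart of \S\ref{sn}.
\item Along a dicritical component, a closed disc bundle with structure group $U(1)$ whose fibres lie in leaves.
\end{itemize}
Let $K_D$ be the closure of the part of $D$ outside these charts. Over $K_D$ we fix a transverse disc fibration, given over each boundary circle by a coordinate of the adjacent chart.

The solid torus $T$ over the circle surrounding a special point is a \emph{door}. It has an angle $\theta:T\to\R/2\pi\Z$, and the leaves cut on it the \emph{orbits} of a flow with $\dot\theta=1$. A homeomorphism between doors, or between neighbourhoods of $K_D$ and $K_{D'}$, is \emph{fibred} if it is foliated, preserves the disc fibrations and the orientations of base and fibres, and preserves the angles up to constants. It is then defined on the divisor too.

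The real flow of the generator identifies the punctured chart of a saddle with $T^*\times[0,1]$, for either of its doors $T$, the leaves being products of orbits by $[0,1]$. The same description holds over $K_D$ when $D$ is compact of valence $2$. A maximal union of consecutive such products, possibly reduced to one door, is a \emph{corridor}. We identify the punctured doors of a corridor with each other. The remaining parts are the \emph{rooms}:
\begin{itemize}
\item the neighbourhood of $K_D$ is a \emph{block} if $D$ has valence $\ge3$, a \emph{cap} if $D$ is compact of valence $1$, and a \emph{collar} if $D$ is a branch of $S$;
\item the other rooms are the charts of the saddle-nodes, of the nodes and of the dicritical components.
\end{itemize}
Rooms and corridors are the vertices and edges of a tree. A saddle-node has a \emph{strong door}, around its strong separatrix, and it has a \emph{weak door} if it is convergent.

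\begin{lema}\label{comb}
\begin{enumerate}[(a)]
\item Each invariant component is joined to a collar by a route in the tree which avoids nodes and dicritical rooms, and which crosses saddle-nodes only from the weak door to the strong door.
\item If $D$ is compact, invariant, of valence $\le2$, and is not the weak separatrix of a saddle-node, then $D^2\le-2$.
\end{enumerate}
\end{lema}

\begin{proof}
(a) Camacho and Rosas \cite[\S2]{CR} prove that each compact invariant component starts a chain of invariant components with the following properties. Two consecutive ones meet at a saddle, or at a saddle-node whose strong separatrix is the second one. The last component has a singular point, not a corner of $E^{-1}(0)$, where its Camacho--Sad index has negative real part. Such a point is a saddle, or a saddle-node whose strong separatrix lies in $S$.

(b) Suppose $D^2=-1$ and contract $D$ to a point, where the foliation has multiplicity $\nu$. Then $\nu+1$ is the number of singular points on $D$. If $\nu=0$ the point is regular. If $\nu=1$ the linear part has exactly two eigendirections. Its ratio $\lambda$ is not in $\Q_{>0}$, for otherwise one of the ratios $\lambda-1$, $\lambda^{-1}-1$ found on $D$ would be. In both cases $E$ is not minimal.
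\end{proof}

Orient a corridor, and orient its orbits as the boundary of the part of the leaves lying ahead. Let $H=H_1(T^*,\Z)\simeq\Z^2$. We orient $H$ so that, on a door of a component with meridian $\m$, the angle increasing along the orbits has cohomology class $\det(\m,\cdot)$. This is independent of the door.

The corridor runs along a chain of invariant components. At an end which is not a block, a collar or a weak door, we complete this chain by one transverse curve: the other axis of the chart, the dicritical component, or a fibre over the cap. Let $D_0,\dots,D_n$ be the completed chain and $\m_0,\dots,\m_n\in H$ its \emph{meridians}. As in \cite[\S3.2]{MM1}, and by Lemma~\ref{comb}(b),
\begin{equation}\label{det}
\det(\m_j,\m_{j+1})=1,\qquad \det(\m_{j-1},\m_{j+1})=-D_j^2\ge2 .
\end{equation}
It follows that
\begin{equation}\label{indep}
\det(\m_0,\m_n)>0\quad\hbox{unless } n=0,
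\end{equation}
and $n=0$ can occur only when one end is a weak door.

The \emph{fibre class} of a block or a collar is the meridian of its component. That of a saddle-node is the class $\ell$ of a loop around the axis tangent to its weak separatrix. At these rooms the extreme meridian of a corridor is the fibre class. At a cap or a dicritical room it is the class of the closed orbits, oriented as the boundary of the room.

By Lemma~\ref{comb}, and since $E^{-1}(0)$ contains a $(-1)$-curve, the corridor of a cap ends at a block or at a weak door. There its orbits turn $q=\det(\m_0,\m_n)$ times. At a block we have $q\ge2$, and the integers $q$ of two caps are coprime, because a common factor would divide the determinant $\pm1$ of $E^{-1}(0)$. Fill the corresponding circles of $K_D$ by discs with a cone point of order $q$. We obtain an orbifold $O_D$ with non-empty boundary and negative Euler characteristic. We give it a hyperbolic metric with geodesic boundary and denote its fundamental group by $\Gamma_D$.

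\subsection{Saddle-nodes}\label{sn}
We write a saddle-node in Dulac's form
\[
x^{k+1}dy=\big(y(1+\mu x^k)+x^{k+1}g(x,y)\big)dx,
\]
with $g(x,0)=0$ if it is convergent. Put
\[
w=\frac1{kx^k},\qquad v=\im w,\qquad \|w\|=|\re w|+|\im w| .
\]
The chart is $N=\{|y|\le1,\ \|w\|\ge R\}$, with one large $R$ for all the saddle-nodes considered. The strong door $T$ lies in $\{|y|=1\}$. We have $dy/dw=-y+o(1)$. Hence a path in a leaf cannot leave $N$ through $T$ while $w$ moves in a direction of argument in $[-\pi/4,\pi/4]$. Also $v$ is strictly monotone, with speed close to $1$, along the orbits of $T$.

The sector $|\arg w-2\pi j|\le\pi$ of the $x$-plane is the $j$-th \emph{sheet}, $j\in\Z/k\Z$. It is bounded by two \emph{saddle rays}. The \emph{nodal ray} $\arg w=2\pi j$ divides it into an upper half, where $v\ge0$, and a lower half. By the sectorial normalization theorem, see \cite{MR}, there are first integrals
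\[
c_j^\pm=(y+o(1))\,e^{w}x^{-\mu}
\]
over the upper and lower halves, injective on the fibres of $x$, such that
\[
c_j^-=c_j^++a_j\ \hbox{ on the nodal ray},\qquad c_{j+1}^-=\chi_j(c_j^+)\ \hbox{ on the saddle ray}.
\]
Here $a_j\in\C$ and $\chi_j\in\mathrm{Diff}(\C,0)$ are the Martinet--Ramis invariants. The saddle-node is convergent if and only if all the $a_j$ vanish, and then $c_j^\pm=0$ on $\{y=0\}$.

The \emph{tract} $\tau_j(c)$ is the set of points over the sheet $j$ where $c_j^+=c$ or $c_j^-=c+a_j$. A \emph{horizontal line} is a curve $v=\mathrm{const}$ in a leaf of $N$, oriented by $\re w$. We shall use two facts.
\begin{enumerate}[(S1)]
\item Over each half-sheet, $(c_j^\pm,v)$ identifies the germ $T^*$ with the germ at infinity of $\C^*\times\{\pm v\ge0\}$. Thus an orbit with $|c_j^+|$ large crosses the nodal ray, an orbit with $|c_j^+|$ small crosses the saddle ray, and both are complete and uniformly close to the core.
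\item For $R_1\ge R$, the part of a tract in $\{\|w\|>R_1\}$ is contractible. Its intersection with $T$ over each half-sheet is connected or empty. The same holds for the whole tract.
\end{enumerate}
For (S1), note that $\log|c_j^\pm|=\re w+O(\log\|w\|)$ on $T$, and that exactly one horizontal line with given $(c,v)$ near infinity starts on $T$. For (S2), take $j=0$ and move $w$ in the direction of argument $\pm\min(\pi/4,|\arg w|/2)$, with the sign of $\arg w$. This preserves the tract and does not decrease $\|w\|$. It pushes each compact set far into the sector $|\arg w|\le\pi/4$, over which the tract is a graph. Finally, an orbit followed away from $\{v=0\}$ has increasing $\|w\|$ and runs to $v=\pm\infty$, where (S1) applies.

\begin{defin}\label{snconj}
A \emph{conjugacy of invariants} between two saddle-nodes with the same $k$ is, for a suitable cyclic numbering of the sheets, a collection of orientation preserving homeomorphisms $\psi_j^\pm$ of $\C$ fixing $0$, such that
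\begin{equation}\label{psi}
\psi_j^-(c+a_j)=\psi_j^+(c)+a_j'\ \hbox{ on }\C,\qquad \psi_{j+1}^-\circ\chi_j=\chi_j'\circ\psi_j^+\ \hbox{ near }0 .
\end{equation}
\end{defin}

Then $a_j=0$ if and only if $a'_j=0$. We obtain a homeomorphism $(c,v)\mapsto(\psi_j^\pm(c),v)$ between the punctured strong doors. In the convergent case we also obtain a fibred homeomorphism $(x,c)\mapsto(x,\psi_j^\pm(c))$ between the weak doors.

\begin{prop}\label{snext}
These maps extend to a germ of foliated homeomorphism $N^*\to N'^*$.
\end{prop}

\begin{proof}
For $p\in N^*$ let $p'$ be the point of $N'$, when it exists, with the same $x$ and with first integral $\psi_j^\pm(c_j^\pm(p))$. By (\ref{psi}) this is unambiguous near $\D$. For $q\in T^*$ let $\hat q\in T'^*$ be its image. Let $J_q$ and $J'_q$ be the horizontal segments which start at $q$ and $\hat q$ and end where
\[
\re w=1+\max(\re w(q),\re w(\hat q)).
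\]
If $q$ tends to the core with $v$ bounded, then $\re w(q)$ and $\re w(\hat q)$ are large and have the same sign. So in all cases $J_q$ and $J_q'$ tend to $\{x=0\}$. Send $J_q$ onto $J'_q$, affinely in $\re w$, and send every other point $p$ to $p'$.

We check that $p'$ exists and is near $\D'$ when $p$ is near $\D$. If $p$ lies beyond some $J_q$ on its horizontal line, then $p'$ lies beyond $J'_q$. If the horizontal line of $p$ extends to $\re w=-\infty$, then $c_j^\pm(p)=0$ and the claim is clear. Otherwise this line starts in a fixed compact part of $\partial N\setminus\{x=0\}$. Then $c$ and $v$ are bounded, $\re w$ is bounded below, and either $\re w$ is large or $c$ is small. So $\psi_j^\pm(c)e^{-w}x^{\mu'}$ is small, as required.

The union of the $J_q$ is closed in $N^*$. Near $\D$ its frontier consists of their final points, where the two definitions agree. The map is therefore continuous, and the symmetric construction gives its inverse.
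\end{proof}

\subsection{Matchings between foliations}
Let $U$ be an open neighbourhood of $\D$. A family of paths $(a_z)$ is \emph{continuous in $U$} if, locally in $z$, it can be replaced by paths homotopic to the $a_z$ in $U^*$ and depending continuously on $z$. When $z$ ranges over a germ, we require this for every $U$, as soon as $z$ is close enough to $\D$.

Two foliated germs $g_1,g_2$ are \emph{homotopic}, $g_1\simeq g_2$, if such a family joins $g_1(z)$ to $g_2(z)$. For a path $a$ close to $\D$, the paths $g_1(a)$ and $g_2(a)$ are then homotopic once the connecting paths are added at their ends. We shall add them tacitly. If $g_1,g_2$ take values in a door and the connecting paths are arcs of orbits, we say that they are \emph{homotopic in the door}.

A \emph{door map} between oriented corridors is a germ of homeomorphism $\varphi:T^*\to T'^*$ which preserves the orbits, their orientation and the transverse orientation. The induced map $\varphi_*:H\to H'$ preserves $\det$.

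\begin{defin}\label{matching}
A \emph{matching} between $\F$ and $\F'$ is, for some choice of $S$ and $S'$, an isomorphism between the trees of rooms which preserves their types, together with a fibred homeomorphism for each block and each collar, and a conjugacy of invariants for each saddle-node. These maps must send each door to the corresponding one, and satisfy:
\begin{enumerate}[(i)]
\item the resulting door maps send the sequence of meridians of each corridor to that of the corresponding corridor;
\item if both ends of a corridor provide a door map, the two maps are homotopic in the door;
\item corresponding nodes have the same ratio $\lambda$, and corresponding dicritical components have the same self-intersection.
\end{enumerate}
\end{defin}

By Lemma~\ref{comb}(a), each corridor receives at least one door map. The precise form of our result is the following.

\begin{teo}\label{main}
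\begin{enumerate}[(1)]
\item A topological conjugacy $h$ with $h(S)=S'$ induces a matching whose fibred homeomorphisms and door maps are homotopic to $h$.
\item A matching gives a topological conjugacy $\Phi$ which lifts and sends $S$ to $S'$.
\item For the matching of \emph{(1)}, one can choose $\Phi$ with the same marking as $h$.
\end{enumerate}
\end{teo}

\section{Topology of the leaves}\label{ch3}

From now on we include each cap, with its corridor, in the adjacent room. In each remaining corridor we choose one door and call it a \emph{wall}. A wall is \emph{strong} if its corridor ends at a strong door.

For each block and each saddle-node, choose a shortest route as in Lemma~\ref{comb}(a), a saddle-node being left through its strong door. The first wall on the route is the \emph{parent wall} of the room, and the next room is its \emph{parent}. The parent is a collar, a block, or a saddle-node entered through its weak door, and its own route is shorter. Each strong wall is the parent wall of its saddle-node. The parent wall of a block is not strong.

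\subsection{Adapted neighbourhoods}
The idea of assembling a neighbourhood from parts in which the leaves are under control comes from \cite{MM2}. We construct arbitrarily small open neighbourhoods $U$ of $\D$, which we call \emph{adapted}. Over a corridor $U$ is a product $T_U\times[0,1]$, where $T_U$ is an open neighbourhood of the core of the door.

If the corridor contains no parent wall, we choose $T_U$ freely. We take it saturated when one end is a cap, a node or a dicritical room. We then treat the blocks and the saddle-nodes, each one before its parent. When a room is treated, $U$ is already known on all its doors except the parent one.

\smallskip
\emph{Blocks.} Cut $K_D$ along disjoint arcs with ends on the parent circle, into a disc $K_0$ and annuli $K_1,\dots,K_m$, one around each of the other $m\ge2$ boundary circles. Over $K_i$ we take $T_{i,U}\times[0,1)$, where $T_i$ is the $i$-th door.

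Let $B$ be a small disc in a fibre over $K_0$, the \emph{central transversal}. We add the plaques over $K_0$ through the points of $B$, which we call \emph{stars}. We choose $B$ so small that a full turn in either direction, starting from a star, stays in $T_{i,U}$. On the parent door we take the boundary arcs of the stars, each one prolonged on both sides over the whole adjacent open arc of $\partial K_i$.

\smallskip
\emph{Saddle-nodes.} In the convergent case let $W$ be the trace of $U$ on the weak door. Choose $\varepsilon$ so small that each point of that door with $|c_j^\pm|<\varepsilon$ can be moved across three sheets, in either direction, within $W$. Then choose $R_1$ so large that $|c_j^\pm|<\varepsilon$ on the saddle rays for $\|w\|>R_1$. We take the union of $\{\|w\|>R_1\}$, of a thin product neighbourhood of $W$, and of the set of points all of whose tracts (one or two) have $|c|<\varepsilon$.

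In the divergent case we take a small $\varepsilon$, choose $R_1$ in the same way, and keep only $\{\|w\|>R_1\}$.

\smallskip
\emph{Other rooms.} Over a collar we take a product, prolonged slightly beyond $\partial S$. Over a cap we take the discs bounded by the orbits of $T_U$. In a node or a dicritical room we take the radial cones over the sets $T_U$, together with a small radially invariant neighbourhood of the node or of the dicritical component.

\smallskip
A \emph{piece} is a connected component of the intersection of a leaf of $U^*$ with a room. In a saddle-node, a piece is an \emph{isolated tract} if it lies in one tract and meets neither a saddle ray nor the weak door.

We attach a \emph{base}, with \emph{faces}, to each block and each saddle-node. For a block, the base is the universal covering of $O_D$, and its faces are the boundary lines. For a saddle-node, the base is the universal covering of the punctured $x$-disc; if the room contains a cap, it is instead the covering of degree $q$, completed by a disc. Its faces are the sectors of the strong door between consecutive nodal rays, and the weak door if its corridor contains a wall.

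\begin{lema}\label{pieces}
\begin{enumerate}[(a)]
\item An isolated tract meets the wall either along one orbit, which crosses the nodal ray, or along two orbits, contained in $\{v>0\}$ and $\{v<0\}$.
\item The universal covering of any other piece of a block or a saddle-node embeds in the base and has at most one wall orbit on each face. These orbits avoid the nodal rays of the strong door. In a saddle-node, nearby pieces are again not isolated tracts.
\item In the other rooms, a piece meeting a wall retracts onto one orbit.
\item The orbits of the walls are $\pi_1$-injective in the adjacent pieces.
\end{enumerate}
\end{lema}

\begin{proof}
Part (a) follows from (S2), and (c) is clear.

Consider a block. Let $\mathbb T$ be the bipartite tree whose vertices are the lifts to the base of $K_0$ and of the $K_i$, the latter with their caps. We still call the lifts of $K_0$ stars. A piece is made of stars and of strips, annuli or discs over the $K_i$. The incidence graph of its universal covering maps to $\mathbb T$ locally injectively, so it is a subtree. A non-parent face corresponds to a vertex of $\mathbb T$. A parent face corresponds to a geodesic line of $\mathbb T$, since $m\ge2$ and the cone orders are at least $2$. A subtree meets a line along a connected set. With our choice of $U$ on the parent door, this gives (b).

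In a convergent saddle-node, a piece which is not an isolated tract consists of a thickened orbit of $W$, its cap if any, and the tracts with $|c|<\varepsilon$ attached along it. If the tracts over two consecutive sheets are both present, they are glued along the saddle ray, and so are their wall orbits. In a divergent saddle-node such a piece is a chain of tracts, glued in the same way along horizontal segments. In both cases $c$ is small or close to $-a_j$, so $|y|<1$ on the nodal rays. This gives (b).

Finally, a closed orbit of a wall lifts to a whole boundary line of the base, which together with (c) gives (d).
\end{proof}

\subsection{Families of paths}
A path in $U^*$ is \emph{admissible} if each of its ends lies on a wall or on a central transversal. By Lemma~\ref{pieces}(d), the universal covering of a leaf is a tree of universal coverings of pieces. Hence an admissible path is homotopic to an arc of an orbit or to a \emph{reduced} product of \emph{segments}. This means that each segment lies in one room, that none is homotopic there to an arc of an orbit, and that consecutive segments lie on opposite sides of a wall. The product is unique up to homotopy and sliding of the junctions along orbits. Segments occur only in blocks and saddle-nodes.

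A \emph{transit} is a segment which lies in an isolated tract or joins two consecutive faces of a strong door. Two transits are never adjacent. A \emph{run} is a maximal subproduct
\[
s_1t_1s_2\cdots t_{r-1}s_r\qquad(r\ge1)
\]
in which the $t_i$ are transits and the $s_i$ are not. The $s_i$ all lie in one room, the room of the run. A junction between two runs is a \emph{crossing}. A path without runs is an arc of an orbit or a single transit.

Each end of a segment in a block determines a subtree of $\mathbb T$: a star, another vertex, or a line. The \emph{bridge} of the segment is the shortest path between these two subtrees; it is trivial if they meet. Its stars belong to the piece, so they give points of $B^*$. The bridge of a run is the sequence of the bridges of its segments $s_i$.

The \emph{foot} of the segment on one of its faces $e$ is the following finite set of vertices.
\begin{itemize}
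\item If $e$ is a line, it is the nearest point projection on $e$ of the other end. It is finite because distinct boundary lines have distinct endpoints at infinity.
\item If $e$ is a vertex and the bridge is not trivial, it is the adjacent star of the bridge.
\item If $e$ is a vertex lying on the line that forms the other end, it consists of the two stars of that line adjacent to $e$.
\end{itemize}
In the last two cases the foot marks one or two points of the wall orbit on $e$. In the last case this holds by the choice of $B$, since one of the two stars belongs to the piece. The feet of a run are those of its extreme segments.

\begin{prop}\label{stable}
In a continuous family of admissible paths, the number of runs and their rooms are locally constant, and the crossings can locally be chosen continuously. For a run in a block, the vertices of its bridge and its feet vary continuously.
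\end{prop}

\begin{proof}
Take a reduced product at the parameter $z_0$ and push it to the nearby leaves. By Lemma~\ref{pieces}, each segment keeps its faces and its nature, with one exception. A transit $t$ in an isolated tract either remains a transit or becomes homotopic to an arc of an orbit. In the second case its neighbours $s_1$ and $s_2$, if both exist, merge into one path in their room. We must show that nothing else cancels.

At $z_0$ the transit joins two orbits, one in $\{v>0\}$ and the other in $\{v<0\}$. Fix a compact subset in each. For $z$ near $z_0$ the displaced subsets still lie in $\{v>0\}$ and $\{v<0\}$. So they are disjoint, even when they lie on a single orbit.

Suppose that $s_1,s_2$ lie in a block, and let $e$ be the vertex of $\mathbb T$ at which they merge. It is a vertex and not a line, since the parent wall is not strong. Apply the remark above to the points marked by the feet of $s_1$ and $s_2$ on $e$: these feet are disjoint. Hence the two other ends meet no common component of $\mathbb T\setminus\{e\}$. So they are distinct, the bridge between them is the concatenation of the two bridges, and the outer feet are unchanged. The argument can be repeated if several transits disappear.

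Suppose that $s_1,s_2$ lie in a saddle-node. Each joins the weak door to the strong door, which it reaches in some tract. Apply the remark to the arcs of the weak door extending three sheets on each side of these two tracts. They lie in $W$ by the choice of $\varepsilon$, and they are disjoint. So the merged path joins two faces which are neither equal nor consecutive.

In both cases the merged path is a segment and not a transit. The new product is reduced, and the proposition follows from uniqueness.
\end{proof}

Consider now a closed loop of admissible paths. Each crossing, and each end lying on a wall, describes a loop in that wall up to sliding along orbits. It therefore has a \emph{class} in $H$.

\begin{prop}\label{annulus}
Suppose that the ends of the paths are not on strong walls. Then the class at each end of a run is a multiple of the fibre class of its room. It is zero if the room is a saddle-node, and it is zero at every crossing.
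\end{prop}

\begin{proof}
Let a run in a block start on a wall, and lift its initial point continuously to a face of the base. After one loop this point has been moved by $\gamma^d$, where $\gamma$ generates the stabilizer of the face. The foot is finite, intrinsically defined and continuous, so it is invariant under $\gamma^d$. Hence $d=0$, and the class is a multiple of the fibre class.

A run in a saddle-node has at least one end on the strong wall of that room, because no segment joins the weak door to itself. Such an end avoids the nodal rays, so its class lies in $\Z\ell$. If the other end is on the weak door, the run is a single segment, and the two ends have the same class in $H_1(N^*)$. This proves the first assertion.

An end on that strong wall is a crossing. By (\ref{indep}) the two fibre classes at this wall are independent, so its class is zero. This proves the second assertion. The remaining crossings lie between two blocks, whose fibre classes are also independent.
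\end{proof}

\begin{prop}\label{anchor}
Let $\Sigma$ be a fibre over $K_D$ in a block. Let $(a_z)_{z\in\Sigma^*}$ be a germ of family of paths, $a_z$ going from $z$ to a point of $\Sigma^*$. There is a unique $g\in\Gamma_D$ such that, in every adapted $U$ and for $z$ small, $a_z$ is homotopic to the lift of $g$ starting at $z$.
\end{prop}

\begin{proof}
We may assume that $\Sigma$ is the central transversal. Fix $U$. We show, by induction along its bridge, that the first run is for small $z$ the lift of a fixed path of $K_D$.

Suppose that this holds up to some star. The next step leaves this star at a point $q(z)$ of a door $T_i$. If the run ends on $T_i$ there is nothing to prove. Otherwise the step goes to the next star, or to the arc where the final parent face passes along $K_i$. Its end depends continuously on $z$. If $T_i$ does not lead to a strong door, the step is an arc of an orbit. Its angle is locally constant (modulo the period, for a cap), hence constant.

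Suppose that $T_i$ leads to a strong door, so that the step may contain a transit. By (S1), the orbits with $c_j^+\to\infty$ are complete and tend to the core. As $q$ parametrizes a fibre of $T_i$, there is a curve $z(t)\to0$ such that $q(z(t))$ lies on these orbits. No transit starts from them. So along this curve the step is an arc of an orbit, of constant angle $\alpha$.

Let $Z$ be a punctured disc so small that the arc of angle $\alpha$ starting at $q(z)$ stays in $U$ for all $z\in Z$. The set of $z\in Z$ for which the step is this arc is open and non-empty. It is also closed. Indeed, by the proof of Proposition~\ref{stable}, a limit of such steps is either the same arc, or a transit between two orbits contained in $\{v>0\}$ and $\{v<0\}$. The second case is impossible, since the limit arc joins the two ends of the step within $U$. So this set is $Z$, and the induction continues.

If there were a second run, the first crossing would describe the fibre class when $z$ turns once around $0$. This contradicts Proposition~\ref{annulus}. Hence $a_z$ is the lift of a fixed $g$. By Lemma~\ref{pieces}, lifts of distinct elements of $\Gamma_D$ are not homotopic. So $g$ is unique and does not depend on $U$.
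\end{proof}

\subsection{Door maps}

\begin{lema}\label{door}
\begin{enumerate}[(a)]
\item Let $T,T'$ be doors of components $D,D'$. A door map $\varphi$ which sends the meridian of $D$ to that of $D'$ is homotopic in the door to a fibred one.
\item Two door maps which are homotopic in the door are isotopic through door maps, and through fibred ones if both are fibred.
\item Let $g_1\simeq g_2$ be foliated maps from $T^*$ to non-strong walls of $\F'$, with $g_1$ inducing an isomorphism on $H_1$. Then the two walls coincide and the maps are homotopic in the door.
\end{enumerate}
\end{lema}

\begin{proof}
(a) The map $\varphi$ preserves the class $\det(\m,\cdot)$ of the angle. So $d=\theta'\circ\varphi-\theta$ has a real determination on $T^*$. Define $\varphi_1(p)$ by following the orbit of $\varphi(p)$ during the time $-d(p)$. We must check that this arc exists and stays near the core.

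Let $V$ be a small closed solid torus around the core, and let $|d|\le C$ on $\partial V$. If $p$ is close to the core, its orbit $p_t$ stays in $V$ for $|t|\le C$. The function $t+d(p_t)$ is increasing. If the forward orbit reaches $\partial V$, this function is non-negative at that time. If not, it tends to $+\infty$, for otherwise $\varphi(p_t)$, and hence $p_t$, would converge off the core. The same holds backwards. So the function vanishes at some time before the orbit leaves $V$, and the required arc lies in $\varphi(V^*)$.

The map $\varphi_1$ preserves the angle, and the same construction applied to $\varphi^{-1}$ gives its inverse. It therefore extends to the cores.

(b) The second map is obtained from the first by flowing during a continuous time $d(p)$. Flow instead during the time $sd(p)$, $0\le s\le1$. On each orbit we get a convex combination of increasing maps. These maps are thus injective and proper near the core, hence germs of homeomorphisms. If both maps are fibred, $d$ is constant.

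(c) The initial points of the connecting paths describe all the classes of $H'$. By Proposition~\ref{annulus} these paths have no run.
\end{proof}

\section{Proof of the main theorem}\label{ch4}

If $\F$ is reduced then so is $\F'$, and Theorem~\ref{A} is trivial. This follows from \cite{CLS} in the non-degenerate case. For a saddle-node it follows from the invariance of the Milnor number and of the index along the strong separatrix \cite{CLS}; see also \cite{CRS}. So we assume that neither germ is reduced. We enlarge $S$ so that $S$ and $S'=h(S)$ contain all the isolated separatrices, and it suffices to prove Theorem~\ref{main}. We regard $h$ as a germ of homeomorphism $M^*\to M'^*$ along $\D$ and $\D'$.

A wall $T$ is \emph{matched} with a wall $T'$ if there is a door map $\varphi:T^*\to T'^*$ with $\varphi\simeq h$. Then $\varphi^{-1}\simeq h^{-1}$. Near $\partial S$ the map $h$ conjugates the holonomies of the separatrices. So on each collar it is homotopic to a fibred homeomorphism onto a collar, and the wall of the collar is matched.

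In \S\ref{s41} and \S\ref{s42} we treat the saddle-nodes and the blocks, each one after its parent. Its parent wall $T$ is then matched with a wall $T'$ by a map $\varphi$. We orient both corridors away from the parent, so that $\varphi_*\m_0=\m_0'$. We shall find on the far side of $T'$ a room of the same type, and construct the maps of Theorem~\ref{main}(1). We shall also check:
\begin{enumerate}
\item[$(\star)$] Each point close to $\D$ on another wall of the room is joined to the parent wall by a path close to $\D$, whose image under $h$ is homotopic to a path in the corresponding room between the corresponding walls.
\end{enumerate}
We complete the matching in \S\ref{s43} and construct $\Phi$ in \S\ref{s44}.

\subsection{Recognition of the saddle-nodes}\label{s41}
For $c\neq0,-a_j$ and $v$ large, let $t(c,v)$ be a path in the tract $\tau_j(c)$ joining its two points of the strong door at heights $v$ and $-v$. By (S2) we can take it in $\{\|w\|>v-1\}$, and it forms a continuous family. For $|c|$ large it is homotopic to an arc of an orbit, in a neighbourhood of $\D$ which shrinks as $c\to\infty$.

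\begin{lema}\label{strong}
Let a strong wall $T$ be matched with a wall $T'$, and fix $c_0\ne0,-a_j$. In any adapted $U'$ the path $h(t(c_0,v))$ has no run for $v$ large. Moreover $T'$ is strong.
\end{lema}

\begin{proof}
Choose $c_1$ so large that $h(t(c_1,v))$ is homotopic in $U'$ to an arc of an orbit for all large $v$. Join $c_1$ to $c_0$ in $\C\setminus\{0,-a_j\}$. For $v$ large the corresponding paths $h(t(c,v))$ form a continuous family in $U'$. Proposition~\ref{stable} gives the first assertion.

Choose $U$ so small that $\tau_j(c_0)$ gives an isolated tract with two wall orbits, and then $U'$ small with respect to $U$. If $T'$ is not strong, $h(t(c_0,v))$ is homotopic to an arc of an orbit in $U'$. Applying $h^{-1}\simeq\varphi^{-1}$, so is $t(c_0,v)$ in $U$. This is false.
\end{proof}

By symmetry, two matched walls are both strong or both non-strong.

Let now $T$ be the parent wall of a saddle-node $N$. Then $T'$ is strong. Its saddle-node $N'$ is on the far side, because the image of the parent does not meet this corridor along a strong door.

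By (S1), the germs of orbits running to $v=+\infty$ are parametrized by $k$ copies of $\C^*$, and likewise for $v=-\infty$. They are the only half-orbits that tend to the core. So $k=k'$, and $\varphi$ induces orientation preserving homeomorphisms $\psi_j^\pm$ between these cylinders. A circle $|c_j^\pm|=1$ at a large height has class $\ell$, whence $\varphi_*\ell=\pm\ell'$. The sign is $+$ by (\ref{indep}). Therefore the $\psi_j^\pm$ preserve each end of $\C^*$, and extend to $\C$ by fixing $0$.

The complete orbits with $c_j^+$ large join the cylinders $(j,+)$ and $(j,-)$. Those with $c_j^+$ small join $(j,+)$ and $(j+1,-)$. So $\varphi$ respects the cyclic numbering of the sheets, and the second relation of (\ref{psi}) holds.

For the first relation, fix $c_0\ne0,-a_j$ and take $U'$ with $\varepsilon'<|\psi_j^+(c_0)|$. By Lemma~\ref{strong}, $h(t(c_0,v))$ is an arc of an orbit or a transit. It starts over the upper half of the sheet $j$, on a tract which in $U'$ reaches neither the upper saddle ray nor the weak door. It ends over the lower half of a sheet, on the same face or a consecutive one. The only such half-sheet within reach is that of the initial sheet. Hence
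\begin{equation}\label{tract}
h(t(c_0,v))\ \hbox{ is homotopic in $U'$ to a path in the tract }\ \tau'_j(\psi_j^+(c_0)).
\end{equation}
Comparing the final points gives $\psi_j^-(c_0+a_j)=\psi_j^+(c_0)+a_j'$. This extends to all $c_0$ by continuity, so the $\psi_j^\pm$ form a conjugacy of invariants.

The associated map of strong doors is homotopic to $\varphi$ in the door. Indeed the two images of a point lie on the same orbit. If $c$ is large or small, this whole orbit is near the core. If $c$ stays in a compact subset of $\C^*$, both images are far out on the same half-orbit.

Suppose that $N$, hence $N'$, is convergent, and let $\varphi_W$ be the associated map of weak doors. For $p$ in the weak door, close to the core, join $p$ within its tract to a point $q$ of $T$. We define a path from $h(p)$ to $\varphi_W(p)$ in three parts: the image of this path under $h$, the connecting path from $h(q)$ to $\varphi(q)$, and a path in the corresponding tract of $N'$.

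The class of this path does not change when $q$ slides along its orbit, which is entirely near the core. By (\ref{tract}), valid in arbitrarily small $U'$, it does not depend on the half-sheet containing $q$. Taking $q$ on a saddle ray, we see that the definitions over consecutive sheets agree. Thus $\varphi_W\simeq h$, and $(\star)$ holds.

Finally, $N$ contains a cap if and only if the orbits of its weak door are closed and null-homotopic near $\D$, by Lemma~\ref{pieces}(d). So $N$ contains a cap if and only if $N'$ does. Otherwise their second walls are matched.

\subsection{Recognition of the blocks}\label{s42}
Let $T$ be the parent wall of the block of $D$, whose fibre class is $\m_n$. Neither $T$ nor $T'$ is strong. Let $\Sigma$ be a fibre over the parent circle of $K_D$, and let $\gamma\in\Gamma_D$ be the class of this circle.

\smallskip
\emph{Step 1: the group.} Take $g\in\Gamma_D\setminus\langle\gamma\rangle$. Its lifts from the points $z\in\Sigma^*$ are not homotopic to arcs of orbits. The same holds for their images under $h$ in a small $U'$, as one sees by applying $h^{-1}\simeq\varphi^{-1}$. So these images have a run. When $z$ turns around $0$, their initial points describe the primitive class $\varphi_*\m_n$. By Proposition~\ref{annulus}, the first run lies in a block adjacent to $T'$, with fibre class $\pm\varphi_*\m_n$.

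If the parent is a block, the fibre class of its image is $\varphi_*\m_0$, which is independent of $\varphi_*\m_n$. So the block just found is on the far side of $T'$; let $D'$ be its component. The sign is $+$, by (\ref{indep}) applied to both corridors.

By Lemma~\ref{door}(a) we may assume that $\varphi$ is fibred on the door of $D$. It restricts to a germ of homeomorphism $\varphi_0:\Sigma\to\Sigma'$. By Proposition~\ref{anchor}, $h$ sends the lifts of any $g\in\Gamma_D$ to the lifts of a unique element $\rho(g)\in\Gamma_{D'}$. By uniqueness $\rho$ is a homomorphism, and $h^{-1}$ provides its inverse. We have $\rho(\gamma)=\gamma'$, and $\varphi_0$ conjugates the holonomy of $g$ to that of $\rho(g)$.

\smallskip
\emph{Step 2: the cyclic order.} The cosets $g\langle\gamma\rangle$ label the parent faces of the base.

\begin{lema}\label{order}
Let $e_1,\dots,e_4$ be distinct parent faces, and let $e'_1,\dots,e'_4$ be the faces which correspond to them under $\rho$. If $\{e_1,e_3\}$ does not separate $e_2$ from $e_4$ in the cyclic order, the same is true of the $e_i'$.
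\end{lema}

\begin{proof}
Fix $U$, then $U'\subset h(U)$, and take $z\in\Sigma^*$ very small. Let $\widetilde L$ and $\widetilde L'$ be the universal coverings of the leaves of $U^*$ and $U'^*$ through $z$ and $h(z)$. The map $h^{-1}$ lifts to $\widetilde L'\to\widetilde L$.

The piece of $z$ has a wall orbit on each $e_i$. Starting from it, use $(\star)$ in the successive parents to reach a point near $\partial S$, in a lifted collar piece $C_i$. These four paths lie in four different branches of the tree of pieces. By $(\star)$ and Step 1, their images end in lifted collar pieces lying beyond the faces $e'_i$.

Join $e_1$ to $e_3$ and $e_2$ to $e_4$ by disjoint arcs of the base. They lift to the piece if $z$ is small. We get paths $\alpha,\beta$ in $\widetilde L$ such that $\alpha\cup C_1\cup C_3$ is disjoint from $\beta\cup C_2\cup C_4$. Prolong $h(\alpha)$ and $h(\beta)$ by short arcs near $\partial S'$, up to the outer ends of the collars. The map $h^{-1}$ sends these arcs into the $C_i$. So we obtain two proper lines in the plane $\widetilde L'$ which do not meet.

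Suppose that $\{e_1',e_3'\}$ separates $e'_2$ from $e'_4$. The four ends of our lines lie in the disjoint branches beyond the $e'_i$. We can therefore modify each line on a compact part so that they meet exactly once, transversally, in the piece of $D'$. In a plane such modifications do not change the intersection number modulo $2$. This is a contradiction.
\end{proof}

\emph{Step 3: the homeomorphism.} Exactly one of the three pairings of four faces is separating. So $\rho$ preserves the separation relation among the parent faces.

The groups $\Gamma_D$ and $\Gamma_{D'}$ are convex cocompact and non-elementary, so $\rho$ induces an equivariant homeomorphism between their limit sets. The attracting fixed points of the conjugates of $\gamma$ are dense. Hence this homeomorphism preserves the separation relation among all quadruples. Two limit points are the ends of a boundary line if and only if no pair of limit points separates them. Thus $\rho$ induces a bijection between the boundary subgroups.

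By the Dehn--Nielsen theorem for Fuchsian groups \cite[\S5.8]{ZVC}, an isomorphism with this property is induced by a homeomorphism of orbifolds $O_D\to O_{D'}$. It preserves the orientation because $\rho(\gamma)=\gamma'$. We may assume that it sends $K_D$ to $K_{D'}$, respects the angles on the boundary circles, and induces exactly $\rho$. Lifting paths from $\Sigma$ and $\Sigma'$, we extend $\varphi$ to a fibred homeomorphism over it. By the definition of $\rho$, this homeomorphism is homotopic to $h$. It sends doors of caps to doors of caps, it matches all the walls of the block, and $(\star)$ holds. The induction is complete.

\subsection{Conjugacy of the trees}\label{s43}
Let $P$ be a node or a dicritical room. Then $P^*$ fibres over a space $Q$. For a node, $Q$ is the interval of values of $|y|/|x|^\lambda$, and the fibres are the nodal separators. For a dicritical component, $Q$ is the complement of the other components of $\D$, and the fibres are the separatrices not in $S$. Each fibre is a radial cone in which every leaf is dense.

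A conjugacy sends germs of separatrices to germs of separatrices. It also sends germs of nodal separators to germs of nodal separators, for arbitrary foliations \cite[Theorem~3]{R3}. So $h$ induces a bijection $\sigma$ from the union of the spaces $Q$ to the union of the spaces $Q'$.

Given $q\in Q$, choose $U'$ so that its walls miss the fibres near $\sigma(q)$. The traces of these fibres on $U'$ are then unions of leaves of $U'^*$, and they fill an open set. Hence $h$ sends the small cones over a neighbourhood of $q$ into these fibres, and $\sigma$ is continuous at $q$. So $\sigma$ is a homeomorphism from $Q$ onto the space $Q'$ of a room $P'$ of the same type.

Composing $h$ with a radial contraction that depends continuously on $q$, we get a foliated map
\[
h_P:P^*\to P'^*
\]
over $\sigma$. It is a fibrewise homotopy equivalence, with inverse given by $h^{-1}$. The ends of $Q$ correspond to the walls of $P$. Projecting radially, we obtain for each wall $T$ of $P$ a map from $T^*$ to a wall of $P'$, which is homotopic to $h$ and is an isomorphism on $H_1$.

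We have now assigned to each room a room of the same type, with a bijection between their walls. The two rooms adjacent to a wall send it to the same wall, by maps which are homotopic in the door. For a parent wall this holds by construction, and for the others it follows from Lemmas~\ref{strong} and~\ref{door}(c).

The two rooms are sent to opposite sides of this wall. If one of them is a node or a dicritical room, this is because their types differ. Otherwise it is because door maps preserve $\det$, which changes sign when a corridor is reversed. We obtain a locally bijective map between trees, that is, an isomorphism. Condition (ii) of Definition~\ref{matching} holds.

To prove (i), we first concatenate the two corridors of each node $P$; the maps on $H$ agree across $P$, thanks to $h_P$. The extreme meridians of each sequence are now fibre classes or classes of closed orbits, so they are preserved. A sequence satisfying (\ref{det}) is determined by its extreme terms \cite[\S4.3]{MM1}. Hence all the meridians are preserved.

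In a sequence containing a node, the orbits have an irrational asymptotic direction in $H\otimes\R$, which a door map preserves. This direction lies between the two meridians of the node, and its slope in that basis is $\lambda$. So the position of the node and its ratio are preserved.

For a dicritical component $D$, the meridians satisfy
\[
D^2\,\m_D+\sum\m_{D_i}=0\quad\hbox{in }H_1(P^*),
\]
where the $D_i$ are the adjacent components and $\m_D$ has infinite order. Applying $h_P$ gives $D^2=D'^2$. This proves (iii) and Theorem~\ref{main}(1).

\subsection{Extension to the divisor}\label{s44}
We now start from an arbitrary matching. We first construct a foliated homeomorphism $\Psi:M^*\to M'^*$ which extends to $\D$ outside the charts of the saddles and saddle-nodes. We then correct it in these charts.

\subsubsection{Construction of $\Psi$}
On blocks and collars $\Psi$ is given. On saddle-nodes we use Proposition~\ref{snext}.

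\emph{Corridors and caps.} By (i), corresponding corridors run along chains of the same length. By Lemma~\ref{door}(a), for each component of the chain the door map is homotopic to a fibred one. We keep the given maps at blocks, collars and weak doors. By (ii) all these maps are homotopic in the door. The isotopies of Lemma~\ref{door}(b) extend them over the products that form the corridor, and the extension is fibred over each $K_D$. At a strong door we insert one more isotopy, in a thin product region that we count as part of the chart. Over a cap the foliation is a product, and the fibred door map extends.

\emph{Nodes.} The two fibred door maps commute with the same irrational linear flow. So they send each invariant torus onto an invariant torus, by a translation in $(\arg x,\arg y)$. We interpolate the radii and the translations over the remaining tori in the boundary of the bidisc. We then extend to the bidisc by the radial flow $(e^{-t}x,e^{-\lambda t}y)$.

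\emph{Dicritical components.} The fibred door maps define isomorphisms of $U(1)$-bundles over small discs around the corners, covering germs of orientation preserving homeomorphisms. Extend these germs to a homeomorphism $D\to D'$. Since $D^2=D'^2$, the bundle isomorphisms extend over it. The resulting map of disc bundles is foliated.

\subsubsection{Modification near the singular points}
Let $p$ be a saddle or a saddle-node, $\Delta$ a branch of $\D$ in its chart, and $T$ the door of $\Delta$. We may assume that $\Psi=\varphi\times\mathrm{id}$, with $\varphi$ fibred, on a product $T\times[-1,0]$ just outside the chart. Parametrize the radii of $\Delta\setminus\{p\}$ by $[0,\infty)$ and lift them to the leaves. This prolongs the product to
\[
\{(q,t):\ q\in T^*,\ -1\le t\le L(q)\}.
\]
Here $L\ge1$ is continuous and tends to infinity at the core. We choose it to grow so slowly that the lifted radii tend to $\Delta$ and that the regions of different branches are disjoint. Together with $\Delta\setminus\{p\}$, this region contains a neighbourhood of $\Delta\setminus\{p\}$ in the chart.

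Choose increasing homeomorphisms $\kappa_L$ of $[-1,L]$, continuous in $L$, which converge on $[-1,0)$, as $L\to\infty$, to a homeomorphism onto $[-1,\infty)$. Put $\kappa(q,t)=(q,\kappa_{L(q)}(t))$ in all these regions and $\kappa=\mathrm{id}$ elsewhere. This is a germ of foliated homeomorphism of $M^*$, isotopic to the identity. Define $\kappa'$ in the same way and set
\[
\Phi=\kappa'\circ\Psi\circ\kappa^{-1}.
\]
For $t$ bounded and $q$ near the core we have
\[
\Phi(q,t)=\big(\varphi(q),\ \kappa_{L'(\varphi(q))}\circ\kappa_{L(q)}^{-1}(t)\big),
\]
and the second coordinate tends to $t$, locally uniformly. So $\Phi$ extends to $\Delta\setminus\{p\}$, and $\Phi^{-1}$ extends likewise.

It remains to consider the points $p$ themselves. If $p_n\to p$, every limit point of $\Phi(p_n)$ lies on $\D'$, in the slightly enlarged chart of $p'$. It must be $p'$, because $\Phi^{-1}$ is continuous at all the other points of $\D'$ in that chart. By symmetry $\Phi$ is a homeomorphism of germs $(M,\D)\to(M',\D')$. It sends $E^{-1}(0)$ to $E'^{-1}(0)$ and preserves the orientations, so it descends to a topological conjugacy. This proves Theorem~\ref{main}(2).

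\subsubsection{Adjustment of the marking}
Suppose that the matching comes from $h$. By construction $\Psi\simeq h$ on the union of the blocks, collars and corridors. By \S\ref{s41}, the connecting paths extend along an arc which joins the two doors of each convergent saddle-node within a tract. We now extend them further, as homotopy classes of ordinary paths in $M'^*$.

Choose an arc across each node, in the boundary of its chart. The translations used in the interpolation can be changed by an arbitrary loop in the torus. We choose them so that the images of this arc under $\Psi$ and $h_P$ are homotopic, relative to the connecting paths at its ends.

On a dicritical room, take $\sigma$ as the homeomorphism of the base. The space of degree one maps of the circle retracts equivariantly onto $U(1)$. So we can take the bundle isomorphism fibrewise homotopic to $h_P$, by a homotopy which agrees with the given one on the doors.

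Let $Y\subset M^*$ be the union of all these sets and arcs. It is connected, and $h$ and $\Psi$ act in the same way on $\pi_1(Y)$, up to conjugation. The fundamental group of a punctured cap, node or saddle-node is generated by any one of its doors. By Van Kampen's theorem, $\pi_1(Y)$ therefore maps onto the fundamental group of the complement of $S$. So $h$, $\Psi$ and $\Phi$ induce the same outer isomorphism of these groups. The complements are aspherical, so the markings coincide \cite[\S2.3]{MM1}. This proves Theorem~\ref{main}(3) and Theorem~\ref{A}.\qed

\section{Topological classification}\label{ch5}

\begin{proof}[Proof of Theorem~\ref{B}]
The two implications are parts (1) and (2) of Theorem~\ref{main}.
\end{proof}

Let us spell out the data involved. A fibred homeomorphism of a block or a collar is determined by a homeomorphism $K_D\to K_{D'}$ and by a germ of homeomorphism of $(\C,0)$ which conjugates the holonomy representations. For a saddle-node one has to solve the equations (\ref{psi}). Conditions (i) and (iii) of Definition~\ref{matching} are numerical. Condition (ii) says that the solutions at the two ends of a corridor correspond under the transition map along its leaves. The classification in dimension two is thus reduced to conjugacy problems in one complex variable. We do not claim to solve those; they include the topological classification of Cremer germs.

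\begin{proof}[Proof of Corollary~\ref{Cor}]
The lift $\Phi$ given by Theorem~\ref{A} preserves the orientations and the components of the exceptional divisor. Hence it preserves the intersection matrix. It sends $(-1)$-curves to $(-1)$-curves and descends to a homeomorphism after their contraction. By induction it descends to every stage of the reduction.

At each stage, its germs at the singular points are local topological conjugacies. Along the regular part of an invariant component it conjugates the holonomy representations.
\end{proof}

After one blow-up, the last statement is the invariance of the projective holonomy. The invariance of the multiplicity also follows, since a conjugacy which extends to the first blow-up preserves it \cite[Theorem~1.1]{R1}.

\end{document}
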